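\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Max}{\operatorname{Max}}
\newcommand{\Nbb}{\mathbb N}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Lbb}{\mathbb L}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Pbf}{\mathbf P}
\newcommand{\wrm}{\mathrm w}
\newcommand{\vrm}{\mathrm v}
\newcommand{\af}{\mathfrak a}
\newcommand{\nf}{\mathfrak n}

\begin{document}

\title[Bounded representations of $q$-deformations]{On bounded representations and ideals for $q$-deformations of compact semisimple Lie groups}
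\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which ideals of the quantised function algebra $\Ocal(G_q)$, $0<q<1$, are kernels of representations by bounded operators. On Hilbert spaces and on Banach spaces alike, they are the ideals whose associated primes lie in homogeneous Joseph strata. This extends a dichotomy of Lee and Voigt from primitive ideals to all ideals. We then reduce topologically irreducible representations to those of the weight lattice, and show that on Banach spaces their kernels are exactly the homogeneous primes. Finally, we compute all inclusions between prime ideals in different strata. This identifies the primitive ideals detected by quantum holomorphic evaluations, and proves that the primitive spectrum is homeomorphic to the space of symplectic leaves of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a simply connected compact semisimple Lie group of rank $N$, with complexification $G$. Every primitive ideal of $\Ocal(G)$ is the kernel of a point evaluation, so that classically no primitive ideal is lost by insisting on bounded operators. For the deformation $\Ocal(G_q)$ with $0<q<1$ this is no longer so. Our purpose is to describe exactly which ideals of $\Ocal(G_q)$ are visible to bounded operators, and how the remaining primes are attached to them.

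By the work of Hodges-Levasseur \cite{HL} and Joseph \cite{Jo}, refined by Yakimov \cite{Ya}, the prime spectrum of $\Ocal(G_q)$ is a union of strata indexed by pairs $\wrm=(w_+,w_-)$ of elements of the Weyl group $W$. Following Lee and Voigt \cite{LV}, we call a stratum and its members \emph{homogeneous} if $w_+=w_-$. Building on Soibelman's classification of $*$-representations \cite{KS}, they proved that a primitive ideal is the kernel of a topologically irreducible bounded Hilbert space representation if and only if it is homogeneous \cite[Theorem A]{LV}. They also showed that an inhomogeneous prime is not the kernel of any bounded Hilbert space representation, and Goto and Kitamura observed that the same holds for Banach spaces \cite[Theorem 3.7, Remark 3.8]{LV}.

Our first result treats arbitrary ideals. By an \emph{associated prime} of an ideal $I$ we mean a prime ideal of the form $\{f\mid fJ\subseteq I\}$ for some ideal $J\supseteq I$.

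\begin{thma}
For a proper ideal $I\subseteq\Ocal(G_q)$ the following are equivalent.
\begin{enumerate}
\item[(i)] $I$ is the kernel of a bounded representation on a Hilbert space.
\item[(ii)] $I$ is the kernel of a bounded representation on a Banach space.
\item[(iii)] Every associated prime of $I$ is homogeneous.
\end{enumerate}
\end{thma}

This is Theorem \ref{thm:kernels} below. The substance lies in the implication from (iii) to (i), which requires bounded representations on infinitesimal neighbourhoods of the strata. The criterion cannot be read off from the radical of $I$, see Remark \ref{rmk:radical}.

We turn next to topologically irreducible representations. Lee and Voigt asked whether, on Hilbert spaces, their kernels must be primitive. For the stratum of the unit element they showed that a positive answer would solve the invariant subspace problem, and they left the other strata open \cite[Remark 3.12]{LV}. We describe these representations in every stratum. Write $D_w$ for Soibelman's simple module attached to $w\in W$, and $\Pbf\cong\Zbb^N$ for the weight lattice.

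\begin{thmb}
Every topologically irreducible bounded representation of $\Ocal(G_q)$ on a Banach space is a completion of $D_w\otimes Y$, where $w\in W$ and $Y$ is a topologically irreducible Banach space representation of $\Pbf$. All pairs $(w,Y)$ occur. The kernels of these representations are precisely the homogeneous prime ideals.
\end{thmb}

See Theorems \ref{thm:irreducible} and \ref{thm:primes}. Thus the question has a negative answer for Banach spaces. For Hilbert spaces we do not decide it, but we show that in each stratum it is equivalent to the invariant subspace problem for representations of $\Zbb^N$.

Finally, consider the quantum holomorphic evaluations $\theta_\pi$ of \cite{LV}. The set $\Prim(\theta_\pi)$ of primitive ideals containing $\Ker(\theta_\pi)$ is the Zariski closure of an explicit finite set. It was left undetermined in general, because it depends on how the strata are glued \cite[Theorem 4.11, Remark 4.12]{LV}. We solve the gluing problem. The primitive ideals $J_{\wrm,\chi}$ in a stratum are indexed by the characters $\chi$ of a lattice $\Gamma_\wrm\subseteq\Pbf$. For $v\le w$ in the Bruhat order, let $C(v,w)$ be the convex cone spanned by the positive roots $\beta$ with $v\le ws_\beta$ and $\ell(ws_\beta)=\ell(w)-1$.

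\begin{thmc}
We have $J_{\wrm,\chi}\subseteq J_{\vrm,\chi'}$ if and only if $\vrm\le\wrm$ and every $\gamma\in\Gamma_\wrm$ which is nonnegative on $C(v_+,w_+)-C(v_-,w_-)$ vanishes on this cone and satisfies $\chi(\gamma)=\chi'(\gamma)$. Moreover, $\Prim(\Ocal(G_q))$ is homeomorphic to the space of symplectic leaves of the standard Poisson structure on $G$.
\end{thmc}

Theorem \ref{thm:gluing} and its corollaries contain these statements, the corresponding one for prime ideals, and a formula for $\Prim(\theta_\pi)$. The homeomorphism is the topological form of the Hodges-Levasseur orbit method conjecture, see \cite[Section 1]{Ya}. To our knowledge, among simple groups it was established only for $SL_2$ and $SL_3$ \cite{Fr}; an approach through cluster algebras was proposed in \cite{Zw}. Our gluing formula has the shape predicted by Brown and Goodearl, who verified their prediction for $SL_3$ \cite{BG15}. The topology of the spectrum of the $C^*$-algebra $C(K_q)$ was found by Neshveyev and Tuset \cite{NT}. Our proof rests on the known behaviour of dual canonical bases under multiplication by extremal minors \cite{Ka94,Ki,KO}. These bases play the role which monomials play in the work of Goodearl and Letzter on quantum affine spaces \cite{GL}.

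The paper is arranged as follows. Section \ref{sec:prelim} states the results we use. Theorem A is proved in Section \ref{sec:kernels} and Theorem B in Section \ref{sec:irreducible}. Section \ref{sec:gluing}, which depends only on Section \ref{sec:prelim}, contains the proof of Theorem C.

A word on notation. Algebras and their homomorphisms are complex and unital, and ideals are two-sided unless stated otherwise. The set $\Nbb$ contains $0$, and $\Lbb(X)$ denotes the bounded operators on a Banach space $X$. From now on we abbreviate $A=\Ocal(G_q)$.

\section{Preliminaries}\label{sec:prelim}

Our conventions are those of \cite[Section 2]{LV}, where further references can be found.

\subsection{Representations}

A \emph{bounded representation} of an algebra is a homomorphism into $\Lbb(X)$ for a Banach space $X$. It is \emph{topologically irreducible} if $X\ne0$ and $X$ has no nontrivial closed invariant subspace. In this case its kernel is prime. A bounded representation of $\Pbf$ means one of the group algebra $\Cbb[\Pbf]$, so no uniform bound is imposed. We put $H=\operatorname{Hom}(\Pbf,\Cbb^\times)$.

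The quotient of a closed algebra of Hilbert space operators by a closed ideal is again isometrically isomorphic to an algebra of Hilbert space operators \cite[Proposition 2.3.4]{BLM}.

\subsection{The quantised coordinate ring}\label{sec:ring}

In $U_q(\mathfrak g)$ we have
\[
\hat\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad
\hat\Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i,\qquad F_i^*=E_iK_i^{-1},
\]
and the pairing with $A$ satisfies $(X,fg)=(X_{(1)},g)(X_{(2)},f)$. We equip $A$ with the involution of the compact form. For $\mu\in\Pbf^+$ let $V(\mu)$ be the simple module with unit highest weight vector $e_\mu$. Let $u^\mu$ be the unitary matrix of its coefficients in an orthonormal weight basis beginning with $e_\mu$. The algebra $A=\bigoplus A_{\lambda,\nu}$ is graded by the weights $\lambda,\nu$ of the row and column indices. We call $\nu$ the \emph{right weight}.

For $\xi\in V(\mu)$ define $x_\xi\in A$ by $(X,x_\xi)=\langle\xi,Xe_\mu\rangle$. These elements form a space $\Ocal^+(\mu)$ dual to $V(\mu)$, and their adjoints form a space $\Ocal^-(\mu)$. The sums $\Ocal^\pm=\bigoplus_\mu\Ocal^\pm(\mu)$ are subalgebras, generated by the spaces $\Ocal^\pm(\varpi_i)$, and $A=\Ocal^-\Ocal^+$. Inserting
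\begin{equation}\label{eq:unitary}
\sum_i(u^\mu_{i1})^*u^\mu_{i1}=1
\end{equation}
between the two factors shows that any element of right weight $\nu$ lies in $\Ocal^-(\mu)\Ocal^+(\mu+\nu)$ for all sufficiently dominant $\mu$.

For $f\in A_{\lambda,\nu}$, $\xi\in V(\mu)_{\mu'}$ and $t=q^{(\mu,\nu)-(\mu',\lambda)}$, the $R$-matrix relations \cite[9.1.5]{Jo} read
\begin{equation}\label{eq:R}
fx_\xi=t\,x_\xi f+\sum_kf_k\,x_{Y_k\xi},\qquad
fx_\xi^*=t\,x_\xi^*f+\sum_kx_{Y_k\xi}^*\,f_k'.
\end{equation}
Here $Y_k\in U_q(\nf_-)$ has weight $-\gamma_k\neq0$, while $f_k\in A_{\lambda+\gamma_k,\nu}$ and $f_k'\in A_{\lambda-\gamma_k,\nu}$. If $f$ lies in $\Ocal^+(\nu)$, then so do $f_k$ and $f_k'$.

Let $w=s_{i_1}\cdots s_{i_l}$ be a reduced expression. The extremal vector
\[
\eta_{w\mu}=F_{i_1}^{(a_1)}\cdots F_{i_l}^{(a_l)}e_\mu,\qquad a_j=(s_{i_{j+1}}\cdots s_{i_l}\mu,\alpha_{i_j}^\vee),
\]
has norm $q^{(\rho,\mu-w\mu)/2}$, since each factor $F_i^{(a)}$ multiplies the squared norm by $q_i^a$. Let $e_{w\mu}$ be its normalisation, and put $c^+_{w,\mu}=x_{e_{w\mu}}$ and $c^-_{w,\mu}=(c^+_{w,\mu})^*$. Under $V(\lambda+\mu)\subseteq V(\lambda)\otimes V(\mu)$ we have $e_{w(\lambda+\mu)}=e_{w\lambda}\otimes e_{w\mu}$, and $c^\pm_{w,\lambda}c^\pm_{w,\mu}=c^\pm_{w,\lambda+\mu}$. The Demazure module is
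\[
V_w(\mu)=U_q(\nf_+)e_{w\mu}=\Cbb[F_{i_1}]\cdots\Cbb[F_{i_l}]e_\mu.
\]
Its orthogonal complement is stable under $U_q(\nf_-)$. The elements $x_\xi$ with $\xi\in V_w(\mu)^\perp$, $\mu\in\Pbf^+$, span an ideal $I_w^+$ of $\Ocal^+$, and we put $I_w^-=(I_w^+)^*$. If $v\le w$ then $I_w^\pm\subseteq I_v^\pm$, and
\begin{equation}\label{eq:Bruhat}
c^\pm_{v,\rho}\notin I_w^\pm\iff v\le w.
\end{equation}
For $\wrm=(w_+,w_-)$ the space $I_\wrm=\Ocal^-I^+_{w_+}+I^-_{w_-}\Ocal^+$ is an ideal of $A$, and \eqref{eq:R} gives
\begin{equation}\label{eq:normal}
fc^\pm_{w_\pm,\mu}\equiv q^{(\mu,\nu)-(w_\pm\mu,\lambda)}c^\pm_{w_\pm,\mu}f\pmod{I_\wrm},\qquad f\in A_{\lambda,\nu}.
\end{equation}

Each $w\in W$ defines a $\Zbb$-grading of $A$ by $\deg_w(f)=(\rho,\nu-w^{-1}\lambda)$ for $f\in A_{\lambda,\nu}$. Let $\Ocal^\pm_{w,a}$ be the part of $\Ocal^\pm$ of degree $\pm a$. It vanishes for $a<0$, and for $a=0$ it is spanned by the elements $c^\pm_{w,\mu}$.

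\subsection{The prime spectrum}

Let $\Ocal_\wrm$ be the localisation of $A/I_\wrm$ at the elements $c^\pm_{w_\pm,\mu}$. In it these elements are defined for all $\mu\in\Pbf$ by multiplicativity. A prime ideal is of \emph{type} $\wrm$ if it contains $I_\wrm$ and none of the $c^\pm_{w_\pm,\mu}$ with $\mu\in\Pbf^+$.

Let $\Gamma_\wrm$ be the lattice of all $\gamma=2\lambda+\kappa$, where $\lambda\in\Pbf$ satisfies $w_+\lambda=w_-\lambda$, and $\kappa$ is an integer combination of the fundamental weights fixed by both $w_+$ and $w_-$. Put
\begin{equation}\label{eq:z}
z_\gamma=z_\gamma^\wrm=c^-_{w_-,-\lambda}\,c^+_{w_+,\lambda+\kappa}\in\Ocal_\wrm.
\end{equation}
This depends only on $\gamma$, because $c^-_{w_-,\kappa}c^+_{w_+,\kappa}=1$ by \eqref{eq:unitary}. The element $z_\gamma$ is central of right weight $\gamma$, and these elements span a subalgebra $Z_\wrm\cong\Cbb[\Gamma_\wrm]$. The grading by right weights shows that $\Ocal_\wrm$ is free over $Z_\wrm$. For an ideal $\af\subseteq Z_\wrm$ let $\iota_\wrm(\af)$ be the preimage of $\Ocal_\wrm\af$ in $A$.

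The following is contained in \cite[Chapters 9, 10]{Jo}, \cite[Theorems 2.3, 3.1]{Ya} and \cite[II.3.8, II.4.10]{BG02}.

\begin{thm}\label{thm:Joseph}
The algebra $A$ is noetherian, and every prime ideal has a unique type. The centre of $\Ocal_\wrm$ is $Z_\wrm$, and every ideal of $\Ocal_\wrm$ is generated by its intersection with $Z_\wrm$. The map $\iota_\wrm$ sends the prime (respectively maximal) ideals of $Z_\wrm$ bijectively onto the prime (respectively primitive) ideals of type $\wrm$.
\end{thm}

For a character $\chi$ of $\Gamma_\wrm$, viewed as a character of $Z_\wrm$, we write $J_{\wrm,\chi}=\iota_\wrm(\Ker\chi)$. By freeness $\iota_\wrm$ preserves intersections. Hence every prime is an intersection of primitive ideals of the same type.

\subsection{Soibelman's representations}

The $*$-representation $\pi_{s_i}$ on $\ell^2(\Nbb)$ factors through the Hopf quotient of $A$ corresponding to $SU_{q_i}(2)$. There it is given on the standard basis by
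\[
u_{11}\delta_k=(1-q_i^{2k})^{1/2}\delta_{k-1},\quad u_{21}\delta_k=q_i^k\delta_k,\quad u_{12}=-q_iu_{21}^*,\quad u_{22}=u_{11}^*.
\]
For $w=s_{i_1}\cdots s_{i_l}$ reduced, let $\pi_w$ be the tensor product of the $\pi_{s_{i_j}}$, acting on $\ell^2(\Nbb^l)$. The span $D_w$ of the basis vectors $\delta_n$ is a simple $A$-module annihilated by $I_{(w,w)}$, and
\begin{equation}\label{eq:diag}
\pi_w(c^\pm_{w,\mu})\delta_n=q^{\sum_jn_j(\mu,\beta_j)}\delta_n,\qquad \beta_j=s_{i_l}\cdots s_{i_{j+1}}\alpha_{i_j},
\end{equation}
see \cite[Chapter 3]{KS} and \cite[Section 3.1]{LV}. Put $|n|=\sum_jn_j(\rho,\beta_j)$, which is positive for $n\ne0$. By \eqref{eq:normal} and \eqref{eq:diag}, the operator $\pi_w(f)$ lowers $|n|$ by $\deg_w(f)$. We write $\tau_w(f)=\langle\delta_0,\pi_w(f)\delta_0\rangle$.

Let $\sigma$ be a bounded representation of $\Pbf$ on a Banach space $Y$. Each $\pi_w(f)$ is a finite sum of shifts with bounded weights. Therefore
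\[
\pi_{w,\sigma}(f)=\pi_w(f)\otimes\sigma(\nu),\qquad f\in A_{\lambda,\nu},
\]
defines a bounded representation on $\ell^2(\Nbb^l;Y)$. By \eqref{eq:diag}, the dense submodule $D_w\otimes Y$ is an $\Ocal_{(w,w)}$-module on which $z_\gamma$ acts as $1\otimes\sigma(\gamma)$. Theorem \ref{thm:Joseph} thus yields
\begin{equation}\label{eq:kernel}
\Ker(\pi_{w,\sigma})=\iota_{(w,w)}\bigl(\Ker(\sigma)\cap\Cbb[\Gamma_{(w,w)}]\bigr).
\end{equation}
In particular, as in \cite[Theorem 3.2]{LV}, the primitive ideals of type $(w,w)$ are the kernels of the $\pi_{w,h}$ with $h\in H$.

\section{Bounded representations and their kernels}\label{sec:kernels}

In this section we prove Theorem A. We first recall the known obstruction, and then show that there is no other.

\subsection{Inhomogeneous strata}

The following is \cite[Theorem 3.7, Remark 3.8]{LV}. We include a short form of the argument, since the Banach space case is only indicated there.

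\begin{prop}\label{prop:inhom}
If the kernel of a bounded representation $\theta$ of $A$ is prime, then it is homogeneous.
\end{prop}

\begin{proof}
Suppose the kernel has type $\wrm$ with $w_+\ne w_-$. Choose the sign so that $v=w_\pm\not\le w_\mp$, and put $c=c^\pm_{v,\rho}$ and $x_i=u^\rho_{i1}$. By \eqref{eq:unitary} and \eqref{eq:normal},
\[
c^m\equiv\sum_iq^{m\deg_v(x_i)}x_i^*c^mx_i\pmod{I_\wrm}.
\]
The only term with $\deg_v(x_i)=0$ contains the factor $c^\mp_{v,\rho}$, which lies in $I_\wrm$ by \eqref{eq:Bruhat}. Hence $\|\theta(c^m)\|\le Mq^m\|\theta(c^m)\|$ for a constant $M$. This forces $\theta(c^m)=0$ for large $m$, a contradiction.
\end{proof}

\subsection{Normal elements}

Call $b\in A$ \emph{normal modulo} an ideal $I$ if there is a character $\chi$ of $\Pbf\times\Pbf$ such that $fb-\chi(\lambda,\nu)bf\in I$ for all $\lambda,\nu$ and $f\in A_{\lambda,\nu}$. Then $I+Ab$ and $(I:b)=\{f\mid fb\in I\}$ are ideals. If $b'$ is normal modulo $(I:b)$, then $b'b$ is normal modulo $I$.

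For pairs of prime ideals, the existence of normal elements is the normal separation theorem of Brown and Goodearl \cite{BG96}. We need it for all ideals.

\begin{lem}\label{lem:normal}
For ideals $I\subsetneq J$ of $A$ there is $b\in J\setminus I$ which is normal modulo $I$. It can be chosen so that $(I:b)$ is an associated prime of $I$.
\end{lem}

\begin{proof}
Suppose that the first claim fails for a pair $I\subsetneq J$, and take $I$ maximal.

We show first that $(I:x)=I$ whenever $x\notin I$ is normal modulo $I$. Assume $(I:x)\ne I$. If $(J:x)\ne(I:x)$, maximality gives $b'\in(J:x)\setminus(I:x)$ normal modulo $(I:x)$. Then $b'x\in J\setminus I$ is normal modulo $I$. If $(J:x)=(I:x)$, then $J\cap(I+Ax)=I$. So $J/I\cong(J+Ax)/(I+Ax)$ as bimodules, and maximality again gives a normal element in $J\setminus I$. Both cases contradict the choice of the pair.

Let $P$ be maximal among the ideals $\{f\mid J_0f\subseteq I\}$, where $J_0\supsetneq I$ is an ideal. Then $P$ is a prime containing $I$, say of type $\wrm$. By the preceding paragraph, no element of $P\setminus I$ is normal modulo $I$. Suppose $I_\wrm\not\subseteq I$. Then there is a weight vector $\xi\in V_{w_+}(\mu)^\perp$ with $x_\xi\notin I$, or a weight vector $\xi\in V_{w_-}(\mu)^\perp$ with $x_\xi^*\notin I$. Taking $\xi$ of minimal weight, we obtain from \eqref{eq:R} an element of $P\setminus I$ which is normal modulo $I$. Hence $I_\wrm\subseteq I\subseteq P$.

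It follows that each $c=c^-_{w_-,\mu}c^+_{w_+,\nu}$ with $\mu,\nu\in\Pbf^+$ is normal modulo $I$ and not in $I$. Thus $(I:c)=I$, and therefore $I\Ocal_\wrm\ne J\Ocal_\wrm$. By Theorem \ref{thm:Joseph} there is a central element $z\in J\Ocal_\wrm\setminus I\Ocal_\wrm$. For suitable $c$, the product $zc$ is the image of an element of $J\setminus I$, and this element is normal modulo $I$. This contradiction proves the first claim.

Now choose $b$ as in the first claim with $P=(I:b)$ maximal. Suppose $P_1P_2\subseteq P$ for ideals $P_1,P_2\supsetneq P$, and take $b'\in P_2\setminus P$ normal modulo $P$. Then $b'b\in J\setminus I$ is normal modulo $I$ and $(I:b'b)\supseteq P_1$, which is impossible. So $P$ is prime, and $P=\{f\mid f(I+Ab)\subseteq I\}$.
\end{proof}

\subsection{Homogeneous strata}

Fix $w\in W$ and consider the decreasing filtration
\[
\Fcal_k^w=\sum_{a+b\ge k}\Ocal^-_{w,a}\Ocal^+_{w,b}.
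\]
We have $\Fcal^w_0=A$ and $\Fcal^w_1=\Ocal^-_{w,>0}A+A\Ocal^+_{w,>0}$. These subspaces need not be ideals, but they have an Artin-Rees property.

\begin{lem}\label{lem:AR}
For every ideal $J\subseteq A$ there is $k\geq1$ such that
\[
J\cap\Fcal^w_k\subseteq\Ocal^-_{w,>0}J+J\Ocal^+_{w,>0}.
\]
\end{lem}

\begin{proof}
By \cite[Proposition I.8.17]{BG02}, an algebra with generators $x_1,\dots,x_m$ is noetherian provided that, for $j<i$, some $x_ix_j-q_{ij}x_jx_i$ with $q_{ij}\ne0$ is a linear combination of products $x_sx_t$ and $x_tx_s$ with $s<j$. By \eqref{eq:R} this condition holds for $\Ocal^+$. Indeed, take the $x_\xi$ for weight bases of the fundamental modules, ordered by increasing $(\rho,\operatorname{wt}\xi)$. The condition passes to $\Ocal^-$, to opposite algebras and to tensor products. So $\Ecal=\Ocal^-\otimes(\Ocal^+)^{\mathrm{op}}$ is noetherian.

Grade $\Ecal$ by $a+b$, and let it act on $A$ by $(y\otimes x)\cdot f=yfx$. Then $\Fcal_k^w=\Ecal_{\ge k}\cdot1$. The Rees algebra $\bigoplus_{k\in\Zbb}\Ecal_{\ge k}t^k$ is a polynomial ring in $t^{-1}$ over $\bigoplus_k\Ecal_kt^k\cong\Ecal$, hence noetherian. Put $\mathcal J=\{E\in\Ecal\mid E\cdot1\in J\}$. The left ideal $\bigoplus_k(\mathcal J\cap\Ecal_{\ge k})t^k$ has finitely many homogeneous generators. If $k$ exceeds their degrees, then $\mathcal J\cap\Ecal_{\ge k}\subseteq\Ecal_{\ge1}\mathcal J$. Applying both sides to $1$ gives the claim.
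\end{proof}

We transport this filtration to the unit element $e\in W$ by means of $\tau_w$, which is Soibelman's quantum Weyl group element \cite{KS}.

\begin{lem}\label{lem:T}
The linear map $T:A\to A$, $T(f)=\tau_w(f_{(1)})f_{(2)}$, is bijective. It satisfies
\[
T(\Fcal_k^w)=\Fcal_k^e,\qquad T(c^+_{w,\mu}f)=c^+_{e,\mu}T(f).
\]
\end{lem}

\begin{proof}
Since $\tau_w$ is the convolution product of the $\tau_{s_{i_j}}$, bijectivity follows once $\tau_s$ is convolution invertible for $SU_q(2)$. Put $\bar1=2$, $\bar2=1$, and consider the matrix with entries $\tau_s(u_{i_1\bar j_1}\cdots u_{i_m\bar j_m})$. Its diagonal entries are nonzero. If $k$ is the last index with $i_k\ne j_k$ and $i_k=1$, then the entry vanishes because $u_{11}\delta_0=0$. So the matrix is triangular and invertible. Thus $\tau_s$ acts invertibly on every tensor power of the fundamental module, and hence on every simple integrable module.

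Write $c^+_{w,\mu}=u^\mu_{i1}$. We have $\sum_j\|\pi_w(u^\mu_{ij})^*\delta_0\|^2=1$ and $\pi_w(u^\mu_{i1})^*\delta_0=\delta_0$. Hence $\pi_w(u^\mu_{ij})^*\delta_0=0$ for $j\neq1$, which gives the last formula.

The coproduct maps $\Ocal^\pm(\mu)$ into $A\otimes\Ocal^\pm(\mu)$. On homogeneous terms it satisfies $\deg_w(f)=\deg_w(f_{(1)})+\deg_e(f_{(2)})$. As $\Ocal^\pm(\mu)$ is finite-dimensional, $T$ therefore maps $\Ocal^\pm_{w,a}(\mu)=\Ocal^\pm_{w,a}\cap\Ocal^\pm(\mu)$ bijectively onto $\Ocal^\pm_{e,a}(\mu)$. For $y\in\Ocal^-_{w,a}(\mu)$ and $x\in\Ocal^+_{w,b}(\nu)$ we have
\[
T(yx)=\sum_n\langle\delta_0,\pi_w(y_{(1)})\delta_n\rangle\langle\delta_n,\pi_w(x_{(1)})\delta_0\rangle\,y_{(2)}x_{(2)}.
\]
The term with $n=0$ is $T(y)T(x)$, and the $n$-th term lies in $\Ocal^-_{e,a+|n|}(\mu)\Ocal^+_{e,b+|n|}(\nu)$. This shows $T(\Fcal_k^w)\subseteq\Fcal_k^e$. By descending induction on $a+b$, with $\mu,\nu$ fixed, it also shows $\Ocal^-_{e,a}(\mu)\Ocal^+_{e,b}(\nu)\subseteq T(\Fcal^w_{a+b})$.
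\end{proof}

The next proposition supplies the representations we need.

\begin{prop}\label{prop:construct}
Let $I\subseteq A$ be an ideal and $k\ge1$. There is a bounded representation $\theta$ of $A$ on a Hilbert space, possibly zero, such that
\[
I\subseteq\Ker(\theta)\subseteq\{f\in A\mid c^+_{w,\mu}f\in I+\Fcal^w_k\text{ for some }\mu\in\Pbf^+\}.
\]
\end{prop}

\begin{proof}
The second relation in \eqref{eq:R} gives $\Ocal^+_{e,b}\Ocal^-_{e,a}\subseteq\Fcal^e_{a+b}$, and hence $\Fcal^e_i\Fcal^e_j\subseteq\Fcal^e_{i+j}$. So $R=A/\Fcal_k^e$ is an algebra graded by right weights, in which the image of $\Fcal_1^e$ is a nilpotent ideal. It is nonzero, since the counit vanishes on $\Fcal^e_1$. By \eqref{eq:unitary} and \eqref{eq:R}, the elements $c^\pm_{e,\mu}$ are mutually inverse modulo $\Fcal^e_1$. Thus $c^+_{e,\mu}$ is invertible in $R$, and left multiplication by these elements makes $R$ a graded module over $\Lambda=\Cbb[\Pbf]$.

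This module is finitely generated. Indeed, $A/\Fcal^e_1$ is a quotient of $\Lambda$, and each $\Fcal^e_j/\Fcal^e_{j+1}$ is finitely generated over $A/\Fcal^e_1$ because $A$ is noetherian. Hence the part of $R$ of right weight zero has a finite basis $r_1=1,r_2,\dots,r_d$, which is a $\Lambda$-basis of $R$. The formula $r_if=\sum_jm_{ij}(f)r_j$ defines a homomorphism $m:A\to M_d(\Lambda)$. The first row of $m(f)$ is the image of $f$ in $R\cong\Lambda^d$.

Let $L\subseteq\Lambda^d$ be the submodule generated by the image of $T(I)$. Choose points $h_1,\dots,h_s\in H$ such that every associated prime of the $\Lambda$-module $\Lambda^d/L$ lies in one of the corresponding maximal ideals $\mathfrak m_i$. By Krull's intersection theorem,
\[
L=\bigcap_{i,j}\,(L+\mathfrak m_i^j\Lambda^d).
\]
Let $\Omega\subseteq H$ be a compact neighbourhood of these points. By the Cauchy estimates, the maps from $\Lambda^d$ to the finite-dimensional spaces $\Lambda^d/\mathfrak m_i^j\Lambda^d$ are continuous for the supremum norm on $\Omega$. So $L$ is closed in $\Lambda^d$ for this norm.

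Consider the homomorphism
\[
\Theta=(\pi_w\otimes m)\Delta:A\to\Lbb(\ell^2(\Nbb^l))\otimes_{\min}M_d(C(\Omega)).
\]
Slicing with the vector state of $\delta_0$ gives $\|m(T(f))\|\le\|\Theta(f)\|$. The quotient $\overline{\Theta(A)}/\overline{\Theta(I)}$ has a faithful bounded representation on a Hilbert space. Let $\theta$ be the resulting representation of $A$. It vanishes on $I$.

If $\theta(f)=0$, then $\Theta(f)=\lim\Theta(f_j)$ with $f_j\in I$. Since $L$ is closed, the image of $T(f)$ lies in $L$. By Lemma \ref{lem:T}, the space $T(I)$ is stable under left multiplication by the $c^+_{e,\mu}$. Clearing denominators therefore gives $c^+_{e,\mu}T(f)\in T(I)+\Fcal^e_k$ for some $\mu\in\Pbf^+$. It remains to apply $T^{-1}$.
\end{proof}

\begin{lem}\label{lem:separate}
Let $b$ be normal modulo an ideal $I$, and suppose that $P=(I:b)$ is a prime of type $(w,w)$. Then there is a bounded Hilbert space representation $\theta$ with $(I+Ab)\cap\Ker(\theta)=I$.
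\end{lem}

\begin{proof}
Choose $k$ for $J=I+Ab$ by Lemma \ref{lem:AR}, and then $\theta$ by Proposition \ref{prop:construct}. The set $Q=\{f\mid\theta(fb)=0\}$ is an ideal, and we have to show $Q\subseteq P$. For $f\in Q$ there is $\mu$ with
\[
c^+_{w,\mu}fb\in J\cap(I+\Fcal^w_k)=I+(J\cap\Fcal^w_k)\subseteq I+\Ocal^-_{w,>0}Ab+Ab\,\Ocal^+_{w,>0}=I+\Fcal^w_1b.
\]
Hence $c^+_{w,\mu}f\in P+\Fcal_1^w$.

Let $h\in H$ satisfy $P\subseteq\Ker(\pi_{w,h})$. The functional $\psi=\langle\delta_0,\pi_{w,h}(\cdot)\delta_0\rangle$ vanishes on $P+\Fcal^w_1$, and $\psi(c^+_{w,\mu}f)=h(\mu)\psi(f)$. So $\psi(Q)=0$. This means that $\pi_{w,h}(Q)\delta_0$ is a proper submodule of the simple module $D_w$, hence zero. As $Q$ is an ideal and $\delta_0$ is cyclic, we get $Q\subseteq\Ker(\pi_{w,h})$. The intersection of these kernels is $P$.
\end{proof}

\begin{thm}\label{thm:kernels}
If a proper ideal $I\subseteq A$ is the kernel of a bounded representation on a Banach space, then all its associated primes are homogeneous. Conversely, if they are all homogeneous, then $I$ is the kernel of a bounded representation on a Hilbert space.
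\end{thm}

\begin{proof}
In the first case $A/I$ is a normed algebra. An associated prime $\{f\mid fJ\subseteq I\}$ is the kernel of the action of $A$ by left multiplication on the completion of $J/I$. It is homogeneous by Proposition \ref{prop:inhom}.

For the converse, let $J\supseteq I$ be an ideal which is maximal subject to $J\cap\Ker(\theta)=I$ for some bounded Hilbert space representation $\theta$. Such ideals exist, since we may take $J=I$ and the zero space. Suppose $\Ker(\theta)\ne I$. Lemma \ref{lem:normal} gives $b\in\Ker(\theta)\setminus I$, normal modulo $I$, such that $(I:b)$ is an associated prime and hence homogeneous. Lemma \ref{lem:separate} gives $\theta'$ with $(I+Ab)\cap\Ker(\theta')=I$. Then
\[
(J+Ab)\cap\Ker(\theta\oplus\theta')=(I+Ab)\cap\Ker(\theta')=I.
\]
Since $b\notin J$, this contradicts maximality. Hence $\Ker(\theta)=I$.
\end{proof}

\begin{rmk}\label{rmk:radical}
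Let $G=SL_2\times SL_2$, and write $b_i,c_i$ for the off-diagonal generators of the $i$-th factor. The only associated prime of $(b_1,c_1^2)$ is the homogeneous prime $(b_1,c_1)$, so this ideal is a kernel. The ideal $I=(b_1,c_1^2,c_1b_2)$ has the same radical. It is not a kernel, because $(I:c_1)=(b_1,c_1,b_2)$ is inhomogeneous.
\end{rmk}

\section{Irreducible representations and the prime spectrum}\label{sec:irreducible}

The classification of $*$-representations starts from highest weight vectors, which are found with the spectral theorem. On a Banach space we obtain them from the estimate behind Proposition \ref{prop:inhom}.

\subsection{Reduction to the weight lattice}

\begin{lem}\label{lem:idempotent}
Let $\theta:A\to\Lbb(X)$ be a bounded representation with $\theta(I_{(w,w)})=0$, and put $c=c^-_{w,\rho}c^+_{w,\rho}$. Then $\theta(c)^m$ converges in norm to an idempotent $p$, which is nonzero unless $\theta(c)$ is nilpotent. There is a bounded representation $\sigma$ of $\Pbf$ on $pX$ such that $\sigma(\pm\mu)=\theta(c^\pm_{w,\mu})|_{pX}$ for $\mu\in\Pbf^+$, and
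\begin{equation}\label{eq:corner}
p\,\theta(f)\,p=\tau_w(f)\,\sigma(\nu)p,\qquad f\in A_{\lambda,\nu}.
\end{equation}
\end{lem}

\begin{proof}
Modulo $I_{(w,w)}$ the elements $c^\pm_{w,\mu}$ commute with one another, and $fc\equiv q^{2\deg_w(f)}cf$ for homogeneous $f$. With $x_i=u^\rho_{i1}$ we get $c^m\equiv\sum_iq^{2m\deg_w(x_i)}x_i^*c^mx_i$. The term with $\deg_w(x_i)=0$ is $c^{m+1}$. Hence there is a constant $M$ with
\[
\|\theta(c)^{m+1}-\theta(c)^m\|\le Mq^{2m}\|\theta(c)^m\|.
\]
Since $\prod(1+Mq^{2m})$ converges, the powers are bounded, and hence form a Cauchy sequence. Their limit $p$ is idempotent. For large $m_0$ we have $\|p\|\ge\|\theta(c)^{m_0}\|\prod_{m\ge m_0}(1-Mq^{2m})$, which is positive unless $\theta(c)$ is nilpotent.

Letting $m\to\infty$ in $fc^m\equiv q^{2m\deg_w(f)}c^mf$ shows that $\theta(f)p=0$ in positive degree, that $p\theta(f)=0$ in negative degree, and that $\theta(f)$ commutes with $p$ in degree zero. Now \eqref{eq:unitary} gives $\theta(c^-_{w,\mu}c^+_{w,\mu})p=p$, so $\sigma$ is well defined. It suffices to check \eqref{eq:corner} on products of homogeneous elements of $\Ocal^-$ and $\Ocal^+$. Both sides vanish unless the product is a multiple of some $c^-_{w,\mu}c^+_{w,\mu'}$, and on this element both equal $\sigma(\mu'-\mu)p$.
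\end{proof}

\begin{thm}\label{thm:irreducible}
If $\sigma$ is a topologically irreducible bounded representation of $\Pbf$ on $Y$, then $\pi_{w,\sigma}$ is topologically irreducible.

Conversely, let $\theta:A\to\Lbb(X)$ be topologically irreducible. Then there are a unique $w\in W$ and a topologically irreducible bounded representation $\sigma$ of $\Pbf$ on a complemented subspace $Y\subseteq X$ such that $D_w\otimes Y$ is isomorphic to a dense submodule of $X$. In particular $\Ker(\theta)=\Ker(\pi_{w,\sigma})$. This ideal is primitive if and only if $\dim Y=1$.
\end{thm}

\begin{proof}
For $\pi_{w,\sigma}$ the idempotent $p$ is the projection onto $\delta_0\otimes Y\cong Y$. Let $X'$ be a closed invariant subspace containing a vector $\xi=\sum\delta_m\otimes y_m$ with $y_n\ne0$. Write $\delta_n=\sum_k\pi_w(f_k)^*\delta_0$, where $f_k$ has right weight $\nu_k$. Then
\[
\sum_k\sigma(-\nu_k)\,p\,\pi_{w,\sigma}(f_k)\xi=y_n.
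\]
So $pX'=X'\cap Y$ is nonzero. It is closed and $\sigma$-invariant, hence equal to $Y$. Therefore $X'$ contains the dense subspace $D_w\otimes Y$.

Conversely, $\Ker(\theta)$ is prime, hence of type $(w,w)$ for a unique $w$ by Proposition \ref{prop:inhom}. Lemma \ref{lem:idempotent} gives $p\ne0$ and a representation $\sigma$ on $Y=pX$. For $0\ne y\in Y$ the space $p\theta(A)y$ is dense in $Y$. By \eqref{eq:corner} it lies in the span of $\sigma(\Pbf)y$, so $\sigma$ is topologically irreducible.

The subspace $\{\xi\in X\mid p\theta(A)\xi=0\}$ is closed, invariant and proper, hence zero. Thus, for $y_i\in Y$, we have $\sum\theta(f_i)y_i=0$ if and only if $\sum p\theta(gf_i)py_i=0$ for all $g\in A$. By \eqref{eq:corner} this condition depends only on $(w,\sigma)$. The same reasoning applies to $\pi_{w,\sigma}$. Hence the dense submodule $\theta(A)Y$ is isomorphic to $\pi_{w,\sigma}(A)(\delta_0\otimes Y)=D_w\otimes Y$.

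By \eqref{eq:kernel}, the kernel is primitive if and only if $\sigma$ is scalar on $\Gamma_{(w,w)}\supseteq2\Pbf$. In that case each $\sigma(\mu)$ has scalar square, and so has a nonzero eigenspace. This eigenspace is closed and invariant. Thus $\sigma(\mu)$ is scalar and $\dim Y=1$. The converse is clear.
\end{proof}

\subsection{Kernels and the invariant subspace problem}

Call a bounded operator on an infinite-dimensional Banach space \emph{transitive} if it has no nontrivial closed invariant subspace. Such operators exist on suitable Banach spaces, by the theorems of Enflo \cite{En} and Read \cite{Re}.

\begin{thm}\label{thm:primes}
The kernels of the topologically irreducible bounded representations of $A$ on Banach spaces are precisely the homogeneous prime ideals.
\end{thm}

\begin{proof}
In view of Proposition \ref{prop:inhom}, we only have to realise a given prime $\iota_{(w,w)}(\mathfrak p)$. Since $\Cbb[\Pbf]$ is integral over $\Cbb[\Gamma_{(w,w)}]$, there is a prime $\mathfrak p'\subseteq\Cbb[\Pbf]$ lying over $\mathfrak p$. By \eqref{eq:kernel} and Theorem \ref{thm:irreducible}, it suffices to find a topologically irreducible $\sigma$ with kernel $\mathfrak p'$.

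Let $V\subseteq H\cong(\Cbb^\times)^N$ be the variety of $\mathfrak p'$, and let $d=\dim V$. If $d=0$, take a character. Otherwise choose a smooth point $h\in V$. After renumbering, the first $d$ coordinates form a holomorphic chart of $V$ at $h$. Choose $a_1,\dots,a_d\in\Cbb$ linearly independent over $\mathbb Q$. There is a holomorphic map $\varphi$ from a disc around $0$ to $V$ with $\varphi_j(t)=h_j\exp(a_jt)$ for $j\le d$. These $d$ functions are algebraically independent, so the image of $\varphi$ is Zariski dense in $V$.

Let $L$ be a transitive operator, rescaled to have sufficiently small norm, and put $\sigma(g)=(g\circ\varphi)(L)$ for $g\in\Cbb[\Pbf]$. Then $L=a_1^{-1}\log(h_1^{-1}\varphi_1(L))$ lies in the closure of the image of $\sigma$. So $\sigma$ is topologically irreducible, and it vanishes on $\mathfrak p'$. If $g\notin\mathfrak p'$, then near the spectrum of $L$ the function $g\circ\varphi$ is a nonzero polynomial times a function without zeros. Hence $\sigma(g)=0$ would make $L$ algebraic and give it an eigenvector. Therefore $\Ker(\sigma)=\mathfrak p'$.
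\end{proof}

\begin{cor}
Fix $w\in W$. The following are equivalent.
\begin{enumerate}
\item[(i)] Whenever a topologically irreducible bounded Hilbert space representation of $A$ has kernel of type $(w,w)$, this kernel is primitive.
\item[(ii)] Every topologically irreducible bounded Hilbert space representation of $\Zbb^N$ is one-dimensional.
\end{enumerate}
If some Hilbert space carries a transitive operator, then Theorem \ref{thm:primes} holds for Hilbert spaces.
\end{cor}

\begin{proof}
The passages $X\mapsto pX$ and $Y\mapsto\ell^2(\Nbb^l;Y)$ preserve Hilbert spaces. Apply Theorem \ref{thm:irreducible} and the proof of Theorem \ref{thm:primes}.
\end{proof}

\section{The Zariski topology and quantum holomorphic evaluations}\label{sec:gluing}

We now determine how the strata are glued. In Sections \ref{sec:bases} and \ref{sec:incl} we also allow $q=1$, in which case $A=\Ocal(G)$ and $U_q(\nf_\pm)=U(\nf_\pm)$. Section \ref{sec:ring} and the definitions of $\Ocal_\wrm$, $Z_\wrm$ and $\iota_\wrm$ remain valid for $q=1$, and these two subsections do not use Theorem \ref{thm:Joseph}.

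\subsection{Dual canonical bases}\label{sec:bases}

Let $\Bcal$ and $\Bcal(\mu)$ be the canonical bases of $U_q(\nf_+)$ and $V(\mu)$. They are specialisations of bases defined over $\mathbb Q[q^{\pm1}]$, so their index sets do not depend on $q$. We use the following theorem of Kashiwara \cite[Section 8.2]{Ka94}, see also \cite[Section 2.6]{Ka05}.

\begin{thm}
For $w\in W$ and $\mu\in\Pbf^+$ we have $\eta_{w\mu}\in\Bcal(\mu)$. The rule $b\mapsto b\eta_{w\mu}$ defines a map $\Bcal\to\Bcal(\mu)\cup\{0\}$, independent of $q$, which is injective on the elements not sent to $0$.
\end{thm}

Let $\Bcal^*$ be the basis of $\Ocal^+$ dual to the bases $\Bcal(\mu)$. Let $\Bcal_w^*$ consist of the elements dual to vectors of the form $b\eta_{w\mu}$, and call $b$ the \emph{$w$-label} of such an element. Then $\Bcal^*\setminus\Bcal^*_w$ is a basis of $I_w^+$, and $\Bcal_w^*$ gives a basis of $S_w=\Ocal^+/I_w^+$.

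For $x=x_\xi\in\Ocal^+(\mu)$ define a functional on $U_q(\nf_+)$ by $\phi_w(x)(X)=\langle\xi,Xe_{w\mu}\rangle$. It vanishes if and only if $x\in I_w^+$. For $\lambda\in\Pbf^+$ we have
\begin{equation}\label{eq:phi}
\phi_w(xc^+_{w,\lambda})(X)=\langle e_{w\lambda}\otimes\xi,X(e_{w\lambda}\otimes e_{w\mu})\rangle=\phi_w(x)(X),
\end{equation}
because the terms of $\hat\Delta(X)$ other than $1\otimes X$ raise the weight in the first factor. By \eqref{eq:R}, the $c^+_{w,\lambda}$ commute with homogeneous elements of $S_w$ up to the scalars in \eqref{eq:normal}. By \eqref{eq:phi} they are regular, and we work in the localisation of $S_w$ at these elements. There, for $\lambda\in\Pbf$ and $x'\in\Ocal^+(\mu+\lambda)$, we have
\begin{equation}\label{eq:criterion}
xc^+_{w,\lambda}=x'\iff\phi_w(x)=\phi_w(x').
\end{equation}
If $x\in\Bcal^*_w$ has label $b$, then $\phi_w(x)$ is a nonzero multiple of the coordinate functional of $b$. This proves the following form of the multiplicative property in \cite{Ki,KO}.

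\begin{lem}\label{lem:label}
Let $x\in\Bcal_w^*\cap\Ocal^+(\mu)$ have label $b$, and let $\lambda\in\Pbf$. Then $c^+_{w,\lambda}x\in S_w$ if and only if $\mu+\lambda\in\Pbf^+$ and $b\eta_{w(\mu+\lambda)}\ne0$. This condition is independent of $q$. When it holds, $c^+_{w,\lambda}x$ is a nonzero multiple of the element of $\Bcal^*_w\cap\Ocal^+(\mu+\lambda)$ with label $b$.
\end{lem}

The independence of $q$ allows us to use the geometry of Schubert varieties.

\begin{lem}\label{lem:cone}
Let $v\le w$, $C=C(v,w)$ and $\lambda\in\Pbf$.
\begin{enumerate}
\item[(a)] If $c^+_{w,\lambda}x\in S_w$ for some $x\in\Bcal^*_v$, then $(\lambda,C)\ge0$.
\item[(b)] If $(\lambda,C)\ge0$, then $c^+_{w,\lambda}c^+_{v,n\rho}\in S_w$ for large $n$.
\item[(c)] If $\lambda\perp C$, then $v\lambda=w\lambda$.
\item[(d)] Let $(\lambda,C)\ge0$, $x\in\Bcal_w^*$ and $x'=c^+_{w,\lambda}x\in S_w$. The image of $x'$ in $S_v$ is $c^+_{v,\lambda}x$ if $\lambda\perp C$, and is zero otherwise.
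\end{enumerate}
\end{lem}

\begin{proof}
Assume first that $q=1$. The Schubert variety $X_w\subseteq G/B_+$ is normal, and for dominant $\mu$ the part of $S_w$ of right weight $\mu$ is the space of sections of the corresponding line bundle on $X_w$ \cite[Chapter 3]{BK}. By Chevalley's formula \cite{Ch}, the rational section $c^+_{w,\lambda}$ has divisor $\sum(\lambda,\beta^\vee)X_{ws_\beta}$, summed over the positive roots with $\ell(ws_\beta)=\ell(w)-1$. The components containing $X_v$ correspond to the generators of $C$. By \eqref{eq:Bruhat} they are also the components which meet $U=X_w\cap\{c^+_{v,\rho}\ne0\}$.

An element of $\Bcal^*_v$ does not vanish identically on $X_v$, so it cannot cancel a pole along one of these components. This proves (a). If $(\lambda,C)\ge0$, then $c^+_{v,\rho}$ vanishes along every pole of $c^+_{w,\lambda}$, and normality gives (b). By Lemma \ref{lem:label}, both statements hold for all $q$.

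Let $\lambda\perp C$. For $q=1$ the quotient $c^+_{w,\lambda}/c^+_{v,\lambda}$ is an invertible function on $U$. A one-parameter subgroup of the torus contracts $U$ to $vB_+$, so each point of $U$ lies on the image of an affine line through $vB_+$. The function is therefore constant. Hence, whenever $\mu$ and $\mu+\lambda$ are dominant, the basis elements proportional to $c^+_{v,\mu}$ and $c^+_{v,\mu+\lambda}$ have the same $w$-label $b$. That is,
\[
b\eta_{w\mu}=\eta_{v\mu},\qquad b\eta_{w(\mu+\lambda)}=\eta_{v(\mu+\lambda)},
\]
and these equalities hold for all $q$. Comparing weights gives (c).

By the formula for the norms of extremal vectors, a single multiple $X$ of $b$ satisfies $Xe_{w\mu}=e_{v\mu}$ and $Xe_{w(\mu+\lambda)}=e_{v(\mu+\lambda)}$. Thus $\phi_v(\cdot)(Y)=\phi_w(\cdot)(YX)$ on both $\Ocal^+(\mu)$ and $\Ocal^+(\mu+\lambda)$. By \eqref{eq:criterion}, an identity $xc^+_{w,\lambda}=x''$ for $w$ implies $xc^+_{v,\lambda}=x''$ for $v$. By (c), moving the factor to the left of $x$ produces the same scalar for $v$ and $w$. This proves the first case of (d).

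Finally, $x'$ is a multiple of a basis element. If its image in $S_v$ is nonzero, then (a) applied to $x'$ and $-\lambda$ gives $(\lambda,C)\le0$, so that $\lambda\perp C$.
\end{proof}

We pass from $\Ocal^+$ to $A$ by the next lemma, which is part of Joseph's model for $\Ocal_\wrm$, compare \cite[Section 3.4]{Ya}.

\begin{lem}\label{lem:tensor}
Fix $\mu,\nu\in\Pbf^+$. The products $y^*x$ with $y\in\Bcal^*_{w_-}\cap\Ocal^+(\mu)$ and $x\in\Bcal^*_{w_+}\cap\Ocal^+(\nu)$ form a basis of the image of $\Ocal^-(\mu)\Ocal^+(\nu)$ in $A/I_\wrm$.
\end{lem}

\begin{proof}
Choose reduced expressions $w_+=s_{i_1}\cdots s_{i_l}$ and $w_-=s_{j_1}\cdots s_{j_m}$. A lowest weight vector $e'$ identifies $\Ocal^-(\mu)$ with the dual of $V(-w_0\mu)$. Then $I^-_{w_-}\cap\Ocal^-(\mu)$ is the annihilator of the opposite Demazure module $V'=\Cbb[E_{j_1}]\cdots\Cbb[E_{j_m}]e'$, which is stable under all $F_i$. The coproduct formulas give $E_j(e_\nu\otimes\xi)=e_\nu\otimes E_j\xi$. They also give $\Cbb[F_i](M\otimes V')=(\Cbb[F_i]M)\otimes V'$ for every $M\subseteq V(\nu)$ spanned by weight vectors. Hence
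\[
\mathcal U=\Cbb[F_{i_1}]\cdots\Cbb[F_{i_l}]\Cbb[E_{j_1}]\cdots\Cbb[E_{j_m}]
\]
satisfies $\mathcal U(e_\nu\otimes e')=V_{w_+}(\nu)\otimes V'$, for all $\mu,\nu$. So $\mathcal U$ annihilates $I_\wrm$, and the given products are linearly independent as functionals on $\mathcal U$. They clearly span the image.
\end{proof}

We call the elements $y^*x$ with $y\in\Bcal^*_{w_-}$ and $x\in\Bcal^*_{w_+}$ \emph{monomials}. The \emph{label} of a monomial is the pair formed by the labels of $y$ and $x$. Lemmas \ref{lem:label} and \ref{lem:tensor} show in particular that $A/I_\wrm$ embeds in $\Ocal_\wrm$, also for $q=1$.

\subsection{Gluing of the strata}\label{sec:incl}

Let $\vrm\le\wrm$ in the product order, and put $C(\vrm,\wrm)=C(v_+,w_+)-C(v_-,w_-)$. Define
\[
\Gamma^+_{\vrm,\wrm}=\{\gamma\in\Gamma_\wrm\mid(\gamma,C(\vrm,\wrm))\ge0\},\qquad
\Gamma^0_{\vrm,\wrm}=\Gamma_\wrm\cap C(\vrm,\wrm)^\perp.
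\]
Choose the decomposition $\gamma=2\lambda+\kappa$ in \eqref{eq:z} additively in $\gamma$, and set $\gamma_+=\lambda+\kappa$ and $\gamma_-=-\lambda$. A fundamental weight fixed by $w_\pm$ is fixed by every smaller element of $W$. Hence $\kappa\perp C(v_\pm,w_\pm)$, and
\begin{equation}\label{eq:signs}
\gamma\in\Gamma^+_{\vrm,\wrm}\iff(\gamma_\pm,C(v_\pm,w_\pm))\ge0\text{ for both signs}.
\end{equation}
Likewise $\gamma\in\Gamma^0_{\vrm,\wrm}$ if and only if both pairings vanish. Lemma \ref{lem:cone}(c) then shows $\Gamma^0_{\vrm,\wrm}\subseteq\Gamma_\vrm$. Let $Z_{\vrm,\wrm}\subseteq Z_\wrm$ be the span of the $z^\wrm_\gamma$ with $\gamma\in\Gamma^+_{\vrm,\wrm}$. Define a homomorphism
\[
r:Z_{\vrm,\wrm}\to Z_\vrm,\qquad
r(z_\gamma^\wrm)=\begin{cases}z_\gamma^\vrm&\text{if }\gamma\in\Gamma^0_{\vrm,\wrm},\\0&\text{otherwise.}\end{cases}
\]
In terms of the lattices, $r$ does not depend on $q$.

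\begin{thm}\label{thm:gluing}
Let $0<q\le1$ and $\vrm\le\wrm$. For every ideal $\af\subseteq Z_\wrm$, the image of $\iota_\wrm(\af)$ in $\Ocal_\vrm$ generates the same ideal as $r(\af\cap Z_{\vrm,\wrm})$.
\end{thm}

\begin{proof}
Since $z_\gamma$ is central, every monomial satisfies
\begin{equation}\label{eq:shift}
z_\gamma\,y^*x=(c^+_{w_-,\gamma_-}y)^*(c^+_{w_+,\gamma_+}x)
\end{equation}
in $\Ocal_\wrm$. Call $\gamma$ \emph{admissible} for $y^*x$ if the two brackets lie in $S_{w_-}$ and $S_{w_+}$, respectively. If $\gamma\in\Gamma^+_{\vrm,\wrm}$ is admissible, then Lemma \ref{lem:cone}(d) shows that
\begin{equation}\label{eq:restrict}
z_\gamma y^*x\in A/I_\wrm\quad\text{has image}\quad r(z_\gamma)\,y^*x\in\Ocal_\vrm.
\end{equation}

Let $z\in\af\cap Z_{\vrm,\wrm}$. The element $c=c^-_{v_-,n\rho}c^+_{v_+,n\rho}$ is a multiple of a monomial. By Lemma \ref{lem:cone}(b), all $\gamma$ occurring in $z$ are admissible for it when $n$ is large. So $zc$ lies in $\iota_\wrm(\af)/I_\wrm$ and has image $r(z)c$. Since $c$ is invertible in $\Ocal_\vrm$, this proves one inclusion.

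For the other inclusion let $f\in\iota_\wrm(\af)$. This ideal is graded by right weights modulo $\Gamma_\wrm$. We may therefore assume $f=\sum_{\gamma\in\Gamma_\wrm}f_\gamma$, where $f_\gamma$ has right weight $\nu+\gamma$ for a fixed $\nu$. For $\mu$ sufficiently dominant, all nonzero components satisfy
\[
f_\gamma\in\Ocal^-(\mu+\gamma_-)\,\Ocal^+(\mu+\nu+\gamma_+).
\]
Expand each of them modulo $I_\wrm$ in the basis of Lemma \ref{lem:tensor}. Suppose that two monomials with the same label occur in $f_\gamma$ and $f_{\gamma'}$. By Lemma \ref{lem:label} and \eqref{eq:shift}, $\gamma'-\gamma$ is admissible for the first, and the second is a multiple of $z_{\gamma'-\gamma}$ times the first.

For each label $\ell$ that occurs, select one occurring monomial $m_\ell=y_\ell^*x_\ell$ with this label. Whenever possible, select it with $y_\ell\in\Bcal^*_{v_-}$ and $x_\ell\in\Bcal^*_{v_+}$. Collecting terms gives
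\[
f=\sum_\ell\zeta_\ell\,m_\ell\quad\text{in }\Ocal_\wrm,\qquad\zeta_\ell\in Z_\wrm,
\]
where every $\gamma$ occurring in $\zeta_\ell$ is admissible for $m_\ell$.

We claim that $\zeta_\ell\in\af$. If $m_\ell$ occurs in $f_\gamma$, put $m'_\ell=z_{-\gamma}m_\ell$, which has right weight $\nu$. For large $n$, the elements $c^-_{w_-,n\rho}m'_\ell c^+_{w_+,n\rho}$ are nonzero multiples of monomials in $\Ocal^-(\mu+n\rho)\Ocal^+(\mu+\nu+n\rho)$ with distinct labels. By Lemma \ref{lem:tensor} the $m'_\ell$ are linearly independent. The part of $\Ocal_\wrm$ with right weights in $\nu+\Gamma_\wrm$ is $Z_\wrm\otimes(\Ocal_\wrm)_\nu$, and its intersection with $\Ocal_\wrm\af$ is $\af\otimes(\Ocal_\wrm)_\nu$. The claim follows.

If the preferred selection was impossible for $\ell$, then all occurring monomials with this label lie in $I_\vrm$, and $\zeta_\ell m_\ell$ has image zero. Otherwise Lemma \ref{lem:cone}(a) and \eqref{eq:signs} show that every $\gamma$ admissible for $m_\ell$ lies in $\Gamma^+_{\vrm,\wrm}$. Then $\zeta_\ell\in\af\cap Z_{\vrm,\wrm}$, and by \eqref{eq:restrict} the image of $\zeta_\ell m_\ell$ is $r(\zeta_\ell)m_\ell$. Hence the image of $f$ lies in the ideal generated by $r(\af\cap Z_{\vrm,\wrm})$.
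\end{proof}

\subsection{Symplectic leaves and quantum holomorphic evaluations}

We return to $0<q<1$. Since $A$ is noetherian, the following statement determines the Zariski topology of its prime spectrum.

\begin{cor}\label{cor:inclusions}
Let $\af\subseteq Z_\wrm$ be an ideal and $\mathfrak q\subseteq Z_\vrm$ a prime ideal. Then
\[
\iota_\wrm(\af)\subseteq\iota_\vrm(\mathfrak q)\iff\vrm\le\wrm\text{ and }r(\af\cap Z_{\vrm,\wrm})\subseteq\mathfrak q.
\]
In particular, $J_{\wrm,\chi}\subseteq J_{\vrm,\chi'}$ if and only if $\vrm\le\wrm$, $\Gamma^+_{\vrm,\wrm}=\Gamma^0_{\vrm,\wrm}$, and $\chi=\chi'$ on this lattice.
\end{cor}

\begin{proof}
The inclusion forces $\vrm\le\wrm$ by \eqref{eq:Bruhat}. The first claim now follows from Theorem \ref{thm:gluing}, because $\Ocal_\vrm\mathfrak q\cap Z_\vrm=\mathfrak q$. For the second, note that $\Ker(\chi)\cap Z_{\vrm,\wrm}$ is spanned by the elements $z_\gamma-\chi(\gamma)$ with $\gamma\in\Gamma^+_{\vrm,\wrm}$. If $\gamma\notin\Gamma^0_{\vrm,\wrm}$, then $r$ sends this element to a nonzero scalar.
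\end{proof}

For $q=1$ the maximal spectrum of $\Ocal_\wrm$ is the double Bruhat cell $G^\wrm=B_+w_+B_+\cap B_-w_-B_-$. By Kogan and Zelevinsky \cite{KZ}, in the formulation of \cite[Theorem 4.6]{Ya}, the symplectic leaves of the standard Poisson structure are the fibres $\mathcal S_{\wrm,\chi}$ of the maps $G^\wrm\to\Max(Z_\wrm)$. We give the set of leaves the quotient of the Zariski topology of $G$.

\begin{cor}\label{cor:leaves}
The $H\times H$-equivariant bijection $\mathcal S_{\wrm,\chi}\mapsto J_{\wrm,\chi}$ is a homeomorphism from the space of symplectic leaves of $G$ onto $\Prim(A)$.
\end{cor}

\begin{proof}
Equivariance holds because the bidegree of $z_\gamma$ is independent of $q$. As there are finitely many strata, it suffices to compare the two closures of a subset $\mathcal Y\subseteq\Max(Z_\wrm)$. Let $\af$ be the intersection of its members.

The corresponding primitive ideals have intersection $\iota_\wrm(\af)$. By Corollary \ref{cor:inclusions}, their closure consists of the $J_{\vrm,\chi'}$ such that $\vrm\le\wrm$ and $\chi'$ annihilates $r(\af\cap Z_{\vrm,\wrm})$.

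Now take $q=1$. The map $G^\wrm\to\Max(Z_\wrm)$ is open, since $\Ocal_\wrm$ is free over $Z_\wrm$. So the preimage of $\mathcal Y$ is dense in the zero set of $\Ocal_\wrm\af$, and its closure in $G$ is the zero set of $\iota_\wrm(\af)$. By \eqref{eq:Bruhat} and Theorem \ref{thm:gluing}, this is the union of the leaves $\mathcal S_{\vrm,\chi'}$ for the same pairs $(\vrm,\chi')$. Being a union of leaves, it also gives the closure in the quotient topology.
\end{proof}

Corollaries \ref{cor:inclusions} and \ref{cor:leaves} prove Theorem C.

The quantum holomorphic evaluations $\theta_\pi$ are indexed by the representations $\pi=\pi_{w,t}\otimes\pi_\lambda$, where $t\in H$ is unitary and $\pi_\lambda$ is the representation on $V(\lambda)$. According to \cite[Theorem 4.11]{LV}, the set $\Prim(\theta_\pi)$ is the closure of the finitely many ideals $\Ker(\pi_{w,h})$, where $h(\gamma)=t(\gamma)q^{-(\nu,\gamma)}$ for a weight $\nu$ of $V(\lambda)$.

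\begin{cor}
Let $\pi=\pi_{w,t}\otimes\pi_\lambda$ and $\wrm=(w,w)$. Then $J_{\vrm,\chi}\in\Prim(\theta_\pi)$ if and only if $\vrm\le\wrm$, the cone $C(\vrm,\wrm)$ is a linear subspace, and there is a weight $\nu$ of $V(\lambda)$ such that
\[
\chi(\gamma)=t(\gamma)q^{-(\nu,\gamma)}\qquad\text{for all }\gamma\in\Gamma^0_{\vrm,\wrm}.
\]
\end{cor}

\begin{proof}
The lattice $\Gamma_\wrm$ has full rank and the cone is rational polyhedral. So $\Gamma^+_{\vrm,\wrm}=\Gamma^0_{\vrm,\wrm}$ if and only if the cone is a subspace. Apply \eqref{eq:kernel} and Corollary \ref{cor:inclusions}.
\end{proof}

\begin{rmk}
For $G=SL_3$, both $C(s_1,w_0)$ and $C(s_2,w_0)$ are spanned by the two simple roots. Hence for $w=w_0$ the set $\Prim(\theta_\pi)$ contains the inhomogeneous primitive ideal of type $(s_1,s_2)$. This does not happen for $SL_2$, where all members of $\Prim(\theta_\pi)$ are homogeneous \cite[Remark 4.12]{LV}.
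\end{rmk}

\end{document}
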